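\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
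\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Littlewood's problem for products of norms]{The exceptional set in Littlewood's problem for products of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aggarwal and Ghosh counted, for almost every matrix, the solutions of multiplicative Diophantine inequalities whose factors are norms of blocks of coordinates. We study the matrices for which such an inequality has no solutions. For vectors and for linear forms, in every dimension and for every splitting into at least two blocks, we prove that they form a set of packing dimension zero. When all blocks have size one, this is the theorem of Einsiedler, Katok and Lindenstrauss on Littlewood's conjecture. Their strategy fails for larger blocks, because the relevant diagonal group can have compact invariant sets of positive entropy. We prove a closing lemma, which replaces the low entropy method, and an isolation theorem, which separates these sets from the Diophantine orbits. The same statement for all matrices would imply Littlewood's conjecture.
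\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\dist{x}$ for the distance from $x\in\R^l$ to $\Z^l$ in the supremum norm, and consider the inequality
\[
q\dist{q\alpha}\dist{q\beta}<\e .
\]
Littlewood conjectured that it has a solution $q\in\N$ for all real $\alpha,\beta$ and all $\e>0$. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the exceptions form a set of dimension zero.

Now replace $\beta$ by a pair of numbers, and consider
\begin{equation}\label{eq:toy}
q\,\dist{q\alpha}\,\max\{\dist{q\beta},\dist{q\gamma}\}^2<\e .
\end{equation}
This is harder to satisfy than $q\dist{q\alpha}\dist{q\beta}\dist{q\gamma}<\e$, since the last two factors must be small together. It is the simplest new member of a family of inequalities studied by Aggarwal and Ghosh \cite{AG}. For Lebesgue almost every parameter, they found the asymptotic number of solutions and the joint distribution of the associated data. This leaves the question that Littlewood asked: for which parameters are there any solutions at all? We show that \eqref{eq:toy}, and every inequality of the family that concerns a vector or a linear form, is soluble outside a set of dimension zero.

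\subsection*{$\e$-approximation}
Fix decompositions $m=m_1+\dots+m_k$ and $n=n_1+\dots+n_r$. Let $\rho_i:\R^m\to\R^{m_i}$ and $\rho_j':\R^n\to\R^{n_j}$ be the coordinate projections. For $\theta\in\M_{m\times n}(\R)$ and $(p,q)\in\Z^m\times\Z^n$ put
\[
\Pi(\theta,p,q)=\prod_{i=1}^k\|\rho_i(p+\theta q)\|_\infty^{m_i}\ \prod_{j=1}^r\max\{1,\|\rho'_j(q)\|_\infty^{n_j}\}.
\]
Following \cite{AG}, given $\e,\eta_1,\dots,\eta_k>0$, a primitive vector $(p,q)$ is an \emph{$\e$-approximate} of $\theta$ if $\Pi(\theta,p,q)\le\e$ and $\|\rho_i(p+\theta q)\|_\infty\le\eta_i$ for all $i$.

The \emph{exceptional set} $\cE$ consists of those $\theta$ which, for some choice of $\e,\eta_1,\dots,\eta_k$, have no $\e$-approximate with $q\ne0$. It does not depend on the choice of norms. If $k=r=1$, it is the set of badly approximable matrices, which has full dimension \cite{Schmidt}.

\subsection*{Main Theorems}

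\begin{thm}\label{thm:main}
Suppose that $k+r\ge3$, and that $n=1$ or $m=1$. Then $\cE$ is contained in a countable union of sets of upper box dimension zero. In particular, $\cE$ has packing dimension zero and Hausdorff dimension zero.
\end{thm}

We deduce this from a statement about bounded orbits. Let $m=m_1+m_2$ with $m_1,m_2\ge1$, let $d=m+1$, and let $X$ be the space of unimodular lattices in $\R^d$. Put
\[
a(t_1,t_2)=\diag\bigl(2^{t_1}I_{m_1},\,2^{t_2}I_{m_2},\,2^{-m_1t_1-m_2t_2}\bigr),\qquad
\Lambda_\theta=\begin{pmatrix}I_m&\theta\\&1\end{pmatrix}\Z^d .
\]
Let $A$ be the group of all $a(t_1,t_2)$, and let $A^+$ be the cone $t_1,t_2\ge0$.

\begin{thm}\label{thm:dyn}
For every compact $K\subset X$, the set
\[
\cB_K=\{\theta\in[0,1)^m:A^+\Lambda_\theta\subset K\}
\]
has upper box dimension zero.
\end{thm}

The restriction to vectors and linear forms cannot simply be dropped.

\begin{prop}\label{prop:obstruction}
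Take $k=2$, $r=1$ and $m_1=m_2=n=2$. If $\cE$ has Hausdorff dimension less than $2$, then Littlewood's conjecture is true.
\end{prop}

\begin{rem}
For $m_1=m_2=1$, Theorem~\ref{thm:dyn} is due to \cite{EKL}, where it is derived from the fact that every compact $A$-invariant subset of $X$ has zero entropy. That fact is false for the group attached to \eqref{eq:toy}; see Example~\ref{exm:rankone}. So Theorem~\ref{thm:dyn} has to use the special form of the lattices $\Lambda_\theta$.
\end{rem}

\begin{rem}
We do not prove that $\cE$ is empty, and we do not estimate the number of approximates of a non-exceptional $\theta$. The dimension of $\cE$ is left open when $m,n\ge2$ and some block has size at least two.
\end{rem}

\subsection{Key Ingredients}
Suppose that $\cB_K$ has positive dimension. Along a boundary ray of $A^+$ we extract a stationary process of positive entropy. Pushing it into the cone gives a compactly supported $A$-invariant measure $\mu$. The high entropy theorem of Einsiedler and Katok \cite{EK} and Ratner's theorem \cite{Ratner} show that the unstable leaves of $\mu$ for the flow $a(t,t)$ lie in a single block. Two further ingredients give a contradiction.

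The first is a closing lemma. An unstable leaf contains more distinguishable points than there are future itineraries, so many of its orbits merge. Each merger produces an integer matrix, and since the leaf lies in a proper subspace, that matrix almost preserves the subspace. From these matrices we build a rational algebra. It plays the role of the exceptional returns of \cite{EKL}, but we do not use the low entropy method. Building an algebraic structure out of many near returns is a familiar device; see for example \cite{EMV}.

The second is an isolation theorem: the translates of the boundary process rarely carry such an algebra. The algebra cannot persist back to the boundary of the cone, where one block is a rational subspace. So it must appear at some moment, and we show that its appearance essentially prescribes a long stretch of the preceding binary digits of $\theta$. This is unlikely when the entropy is positive. The pattern is that of the linearisation technique of Dani and Margulis \cite{DM}, with non-concentration near hyperplanes as in \cite{KLW}. The difficulty is that our measures can have arbitrarily long gaps between branching scales. We overcome it with a Liouville inequality, which makes the prescribed stretch proportional to the length of the visit. The stationary processes that we use are Furstenberg's CP-chains \cite{Furstenberg,Hochman}.

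\subsection{Structure of the paper}
Section~\ref{sec:cor} gives Diophantine consequences, discusses earlier work and proves Proposition~\ref{prop:obstruction}. Sections~\ref{sec:not} and~\ref{sec:digit} contain notation and general facts. Section~\ref{sec:leaves} locates the unstable leaves, and Section~\ref{sec:closing} proves the closing lemma. Section~\ref{sec:boundary} constructs the boundary process, and Section~\ref{sec:isolation} proves the isolation theorem. The main theorems are proved in Section~\ref{sec:proof}.

\section{Diophantine Corollaries and Prior Work}\label{sec:cor}

\subsection{Littlewood's inequality for two vectors}

\begin{cor}
Let $m_1,m_2\ge1$. For all $(\alpha,\beta)\in\R^{m_1}\times\R^{m_2}$ outside a set of packing dimension zero,
\[
\liminf_{q\to\infty}\,q\,\dist{q\alpha}^{m_1}\dist{q\beta}^{m_2}=0 .
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, the infimum over $q\in\N$ is zero outside such a set. If it is attained at $q$, it is also attained at every multiple of $q$.
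\end{proof}

In particular the conclusion holds almost everywhere for every measure that gives zero mass to sets of dimension zero. No curvature or irrationality assumption on the measure is needed.

\subsection{Weighted badly approximable vectors}
For positive weights $\mathbf r=(r_1,\dots,r_m)$ with sum one, put
\[
c(\theta,\mathbf r)=\inf_{q\in\N}\,q\max_i\dist{q\theta_i}^{1/r_i}.
\]
The vectors with $c(\theta,\mathbf r)>0$ for finitely many prescribed weights have full dimension \cite{BPV,Beresnevich}. For $0<s<1$, let $\mathbf r(s)$ have its first $m_1$ entries equal to $s/m_1$ and its last $m_2$ entries equal to $(1-s)/m_2$.

\begin{cor}
The set of $\theta\in\R^m$ with $\inf_{0<s<1}c(\theta,\mathbf r(s))>0$ has packing dimension zero.
\end{cor}

\begin{proof}
Let $t_1,t_2>0$ and $t_0=m_1t_1+m_2t_2$. A nonzero vector of $a(t_1,t_2)\Lambda_\theta$ of supremum norm at most $\delta<1$ has $q\neq0$, and it shows that $c(\theta,\mathbf r(m_1t_1/t_0))\le\delta$. So $A^+\Lambda_\theta$ is bounded for every $\theta$ in the set, and Theorem~\ref{thm:dyn} applies.
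\end{proof}

\subsection{Comparison with earlier work}
The results of \cite{AG}, which extend those of Shapira and Weiss \cite{SW} to multiplicative inequalities, imply that $\cE$ has Lebesgue measure zero. Finer metric information, such as the central limit theorems of \cite{BFG}, also concerns Lebesgue typical parameters. The classical results of Cassels and Swinnerton-Dyer \cite{CSD} and of \cite{EKL} concern products of scalar factors. I have not found Theorem~\ref{thm:main} in the literature when some block has size at least two.

The classification of positive entropy measures in \cite{EKL,EL15} is for maximal split tori. Our group $A$ is not maximal once a block has size at least two. Non-maximal tori are known to have irregular orbit closures \cite{Maucourant}. The following example, which is not used later, shows what happens here.

\begin{exm}\label{exm:rankone}
Let $m_1=1$ and $m_2=2$. Embed $\Z[\sqrt2]^2$ as a lattice in $\R^4$, using one real embedding for the first and last coordinates and the other for the middle two. Rescale it to a point $x\in X$. The orbit of $x$ under $\SL_2(\R)\times\SL_2(\R)$ is closed, and $a(t,0)$ lies in the first factor. This flow has a compact invariant set $Y$ of positive entropy in the closed orbit, since its bounded orbits fill a set of full dimension \cite{KM}. The flow $a(-t,t)$ is scalar on both planes, so it is periodic on the closed orbit, with period given by a unit. Thus $AY$ is a compact $A$-invariant set of positive entropy.
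\end{exm}

\subsection{The case of matrices}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
Suppose that $|q|\dist{q\alpha}\dist{q\beta}\ge c>0$ for all integers $q\ne0$. For $\zeta,\zeta'\in\R$, let $\theta$ be the $4\times2$ matrix with row blocks
\[
\begin{pmatrix}\alpha&\zeta\\0&\alpha\end{pmatrix},\qquad\begin{pmatrix}\beta&\zeta'\\0&\beta\end{pmatrix}.
\]
Let $q=(q_1,q_2)\ne0$. If $q_2\ne0$, the second rows of the blocks give $\Pi(\theta,p,q)\ge c^2$. If $q_2=0$, the first rows give the same bound. So $\cE$ contains a plane.
\end{proof}

\section{Notations}\label{sec:not}

Until the proof of Theorem~\ref{thm:main} we work in the setting of Theorem~\ref{thm:dyn}, and the letters $k,n,r$ are free for other uses. Logarithms and entropies are to base $2$. Vectors carry the Euclidean norm and matrices the operator norm.

\subsection{The diagonal group}
Write $\R^d=E_1\oplus E_2\oplus\R e$, where $\dim E_i=m_i$ and $e$ is the last basis vector, and put $E=E_1\oplus E_2$. We give the line $\R e$ the index $0$. For a matrix $T$, the block $T_{ij}$ maps the summand with index $j$ to the summand with index $i$. The blocks $T_{EE}$, $T_{E0}$ and $T_{0E}$ are defined in the same way.

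For $s\in E$, let $u(s)$ fix $E$ pointwise and send $e$ to $e+s$. Thus $\Lambda_\theta=u(\theta)\Z^d$. Put
\[
g_t=a(t/d,t/d),\qquad b_t=a\bigl(t/(m_1+1),0\bigr),\qquad w_t=g_tb_{-t},\qquad g=g_1,\quad b=b_1 .
\]
We will use the following facts.
\begin{itemize}
\item Conjugation by $g_t$ multiplies $T_{E0}$ by $2^t$, multiplies $T_{0E}$ by $2^{-t}$, and fixes $T_{EE}$ and $T_{00}$.
\item For $s\in E_1$, we have $b_tu(s)b_{-t}=u(2^ts)$, and $w_t$ commutes with $u(s)$.
\item Conjugation by $g_t$ or $b_t$ changes norms by a factor of at most $2^{|t|}$.
\item The elements $a(t_1,t_2)$ with $t_2\ge0$ are exactly the $w_rb_t$ with $r\ge0$ and $t\in\R$.
\end{itemize}

\subsection{Lattices in a compact set}
For $x\in X$, let $\End(x)$ be the ring of real matrices $T$ with $Tx\subset x$, and let $\End_\Q(x)$ be its rational span. A subspace is \emph{rational} for $x$ if it is spanned by vectors of $x$.

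Fix a compact $K\subset X$. Constants $c,C>0$ and implied constants may depend on $K$ and $d$, and on any process under discussion. Every $x\in K$ has a basis of bounded norm. In this basis $\End(x)=\M_d(\Z)$ and norms are distorted by a bounded factor. Hence $\End(x)$ has $O(H^{d^2})$ elements of norm at most $H$, for $H\geq 1$. By Cramer's rule, the solutions of a homogeneous linear system in at most $d^2$ unknowns, with integer coefficients of size $O(H)$, are spanned by integer solutions of size at most $H^{C}$, provided that $H$ is large. Finally, the covolumes of sublattices of lattices in $K$ are bounded below.

\begin{lem}\label{lem:liouville}
Let $z\in K$.
\begin{enumerate}
\item If $g_tz\in K$ for all $t\ge0$, then $|Te|\gg\|T\|^{-m}$ for every nonzero $T\in\End(z)$.
\item Suppose that $z$ contains the standard lattice $\Z^{m_2}\subset E_2$, and that $b_tz\in K$ for all $t\in\R$. If $v=v_1+v_2+v_0e\in z$, with $v_i\in E_i$, is not in $E_2$, then $|v_1|^{m_1}|v_0|\gg1$.
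\item If $W\ne0,\R^d$ is rational for $z$ and $\tau\ge0$, then one of the two lattices $g_{\pm\tau}(z\cap W)$ has covolume $\gg2^{\tau/d}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $\varphi$ in a bounded basis of the dual lattice with $\varphi T\ne0$. The functional $\varphi Tg_{-t}$ is a nonzero vector of the dual of $g_tz$, so its norm is bounded below for $t\ge0$. Its restriction to $E$ is $O(2^{-t/d}\|T\|)$, and its value at $e$ is $O(2^{mt/d}|Te|)$. Take $2^{t/d}$ to be a large constant multiple of $\|T\|$.

(2) The sublattice $b_t(\Z^{m_2}+\Z v)$ has covolume $|b_t(v_1+v_0e)|$. This is bounded below for all $t$. Minimise over $t$.

(3) Let $j=\dim W$. The wedge of a basis of $z\cap W$ has norm $\gg1$. It has two orthogonal components, which $g_t$ multiplies by $2^{jt/d}$ and $2^{-(d-j)t/d}$.
\end{proof}

\subsection{Leafwise measures}
Let $\mu$ be a compactly supported $A$-invariant probability measure on $X$. For distinct $i,j\in\{0,1,2\}$, let $U_{ij}$ be the group of matrices $1+N$ with $N$ supported in the block $(i,j)$. These six groups are the coarse Lyapunov subgroups of $A$. Write $\mu^{ij}_x$ for the leafwise measures of $\mu$ along $U_{ij}$, and $\mu_x^E$ for those along $u(E)=U_{10}U_{20}$. We view $\mu^E_x$ as a measure on $E$. A leafwise measure is \emph{trivial} if it is supported at the identity. We use the following results, for which see \cite{EK} and \cite[\S\S6--9]{EL10}.

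\begin{enumerate}
\item[(L1)] Leafwise measures are equivariant under $A$. On a conull set, the leafwise measures at $x$ and at $ux$ are proportional after translation by $u$.
\item[(L2)] The leafwise measures of $\mu$ agree almost everywhere with those of its $A$-ergodic components. The measures $\mu_x^E$ also agree with those of its $g$-ergodic components.
\item[(L3)] Let $h(x)$ be the entropy of $g$ on the $g$-ergodic component of $x$. For almost every $x$, the $\mu_x^E$-measure of the ball of radius $2^{-n}$ about $0$ is $2^{-(h(x)+o(1))n}$. Moreover, $h(x)=0$ if and only if $\mu_x^E$ is trivial, and also if and only if the leafwise measure along $U_{01}U_{02}$ is trivial.
\item[(L4)] (Product structure.) Almost everywhere, $\mu_x^E$ is proportional to $\mu_x^{10}\times\mu_x^{20}$. The same holds for $U_{01}U_{02}$.
\item[(L5)] (High entropy theorem.) If $\mu$ is $A$-ergodic and $i,j,k$ are distinct, then for almost every $x$ the measure $\mu$ is invariant under the commutators of elements of $\supp\mu_x^{ij}$ with elements of $\supp\mu_x^{jk}$.
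\end{enumerate}

\section{Digit Processes}\label{sec:digit}

This section describes the stationary processes that are used in both the closing lemma and the isolation theorem. Let $(a,F)$ be either $(b,E_1)$ or $(g,E)$, so that $au(s)a^{-1}=u(2s)$ for $s\in F$. Let $\Omega\subset F$ be the set of vectors with all coordinates in $\{0,1\}$.

\begin{defn}
A \emph{digit process} for $a$ is a stationary ergodic sequence $(y_j,\omega_j)_{j\in\Z}$ with values in $X\times\Omega$ such that $y_{j+1}=u(\omega_{j+1})\,a\,y_j$.
\end{defn}

Let $\cF_j$ be the $\sigma$-algebra generated by the $(y_i,\omega_i)$ with $i\le j$. It is already generated by $y_j$ and the $\omega_i$ with $i\le j$. Put
\[
\xi_j=\sum_{i\ge1}2^{-i}\omega_{j+i},\qquad x_j=u(\xi_j)y_j ,
\]
so that $x_{j+1}=ax_j$. Let $\sigma_j$ be the conditional law of $\xi_j$ given $\cF_j$. The \emph{entropy} of the process is the conditional entropy of $\omega_1$ given $\cF_0$.

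\begin{lem}\label{lem:V}
There is a linear subspace $V\subset F$ such that, almost surely, the affine hull of $\supp\sigma_j$ is a translate of $V$ for every $j$. If the entropy is positive, then $\sigma_j$ almost surely has no atoms, and $V\ne0$.
\end{lem}

\begin{proof}
Let $V_j$ be the direction of this affine hull. Since $\xi_0=(\omega_1+\xi_1)/2$, the image of $\sigma_1$ under $\xi\mapsto(\omega_1+\xi)/2$ is almost surely absolutely continuous with respect to $\sigma_0$. Hence $V_1\subset V_0$. By stationarity the dimensions agree, so $V_1=V_0$. By ergodicity $V_0$ is constant.

If the entropy is positive, the ergodic theorem shows that the conditional probability given $\cF_0$ of the observed word $\omega_1\cdots\omega_n$ tends to zero. Each point has finitely many binary expansions, so $\sigma_0$ has no atoms.
\end{proof}

Suppose that $V\ne0$, and let $\eta>0$. Call $j$ \emph{regular} if $\sigma_j\{|\psi|>\eta\}\ge\eta$ for every affine function $\psi:F\to\R$ whose linear part has norm one on $V$. This event belongs to $\cF_j$. No such $\psi$ vanishes on $\supp\sigma_j$. So by compactness, almost surely $j$ is regular for all small enough $\eta$. We fix $\eta<1$ so that $0$ is regular with probability greater than $1/2$. Let $\cR(j,N)$ be the event that at least half of the integers in $[j,j+N)$ are regular.

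\begin{lem}\label{lem:nonconc}
There is $\gamma>0$ with the following property. For every $\cF_j$-measurable affine map $\psi:F\to\R^d$ whose linear part has norm at least one on $V$,
\[
\Prob\bigl(|\psi(\xi_j)|\le2^{-N}\text{ and }\cR(j,N)\,\big|\,\cF_j\bigr)\ll2^{-\gamma N}.
\]
\end{lem}

\begin{proof}
We may take $j=0$, and assume that $\psi$ is scalar with linear part of norm one on $V$. Put
\[
\psi_i(\xi)=2^i\psi\Bigl(\sum_{l=1}^{i}2^{-l}\omega_l+2^{-i}\xi\Bigr).
\]
This function is $\cF_i$-measurable, has the same linear part as $\psi$, and satisfies $\psi_i(\xi_i)=2^i\psi(\xi_0)$. Let $B_i\in\cF_i$ be the event that $|\psi_i|\le1$ somewhere on $\supp\sigma_i$. If $|\psi(\xi_0)|\le2^{-N}$, then $B_i$ holds for $0\le i\le N$.

Choose $k$ with $2^{-k}(1+\sqrt d)\le\eta$. On $B_{i+k}$ we have $|\psi_{i+k}(\xi_{i+k})|\le1+\sqrt d$, and hence $|\psi_i(\xi_i)|\le\eta$. Therefore $\Prob(B_{i+k}\mid\cF_i)\le1-\eta$ whenever $i$ is regular. Fix a residue class modulo $k$. By successive conditioning, the product of
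\[
\mathbf 1_{B_{i+k}}\,(1-\eta)^{-\mathbf 1\{i\text{ is regular}\}}
\]
over the $i\in[0,N-k]$ in this class has conditional expectation at most one. On $\cR(0,N)$, some class contains at least $N/2k-1$ regular such $i$. So the probability in question is at most $k(1-\eta)^{N/2k-1}$.
\end{proof}

\section{The Unstable Leaves}\label{sec:leaves}

The aim of this section is the following proposition.

\begin{prop}\label{prop:oneblock}
Let $\mu$ be a compactly supported $A$-invariant and ergodic probability measure on $X$. Then at least one of $\mu_x^{10}$ and $\mu_x^{20}$ is trivial almost everywhere.
\end{prop}

We need two lemmas. Put $Y=\supp\mu$.

\begin{lem}\label{lem:elementary}
Let $x\in Y$.
\begin{enumerate}
\item If $N\ne0$ is supported in a block $(0,i)$ or $(i,0)$ with $i\in\{1,2\}$, then $\exp(\R N)x\not\subset Y$.
\item If $W$ is $A$-invariant, is rational for $x$, and contains $e$, then $W=\R^d$.
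\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $N$ is in a block $(0,i)$, and take $v\in x$ with $Nv\ne0$. For a suitable $t$, the vector $\exp(tN)v$ lies in $E$. The flow $g_{-\tau}$ contracts it to zero, so $\exp(tN)x\notin Y$. For a block $(i,0)$, apply the same argument to the dual lattices.

(2) Write $W=W_1\oplus W_2\oplus\R e$ with $W_i\subset E_i$. The covolume of $a(x\cap W)$ is bounded below for $a\in A$. Hence $\det(a|_W)=1$ for all $a\in A$, which forces $\dim W_i=m_i$.
\end{proof}

\begin{lem}\label{lem:nounipotent}
The measure $\mu$ is not invariant under any nontrivial element of $U_{12}$ or $U_{21}$.
\end{lem}

\begin{proof}
Suppose that it is invariant under $1+N$. Conjugating by $A$ shows that it is invariant under $\exp(\R N)$. For $x\in Y$, let $\mathbf L_x$ be the smallest algebraic subgroup of $\SL_d$ that contains $\exp(\R N)$ and is defined over $\Q$ for the rational structure given by $x$. It is connected. It has no nontrivial algebraic characters, since their common kernel is defined over $\Q$ and contains $\exp(\R N)$. By Ratner's theorem \cite{Ratner}, in the form given in \cite[\S3]{Shah}, the closure of $\exp(\R N)x$ is $\mathbf L_x(\R)^\circ x$. So this set lies in $Y$.

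Let $\mathfrak l_x$ be the real Lie algebra of $\mathbf L_x$. It depends measurably on $x$, and $\mathfrak l_{ax}=a\mathfrak l_xa^{-1}$ for $a\in A$. A recurrent point of a positive diagonal matrix acting on a Grassmannian is fixed. So by Poincar\'e recurrence, $A$ normalises $\mathfrak l_x$ for almost every $x$. For such $x$, the algebra $\mathfrak l_x$ is the sum of its block diagonal part and its intersections with the six other blocks. By Lemma~\ref{lem:elementary}(1), the four intersections involving the index $0$ vanish. Thus $\mathbf L_x$ preserves $\R e$, and therefore fixes $e$. Its space of fixed vectors is rational for $x$, is $A$-invariant, contains $e$, and is not $\R^d$. This contradicts Lemma~\ref{lem:elementary}(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:oneblock}]
By ergodicity, each $\mu_x^{ij}$ is either trivial almost everywhere or nontrivial almost everywhere. Suppose that $\mu_x^{10}$ and $\mu_x^{20}$ are both nontrivial. By (L3) and (L4), one of $\mu_x^{02}$ and $\mu_x^{01}$ is nontrivial. Since $\R e$ is one-dimensional, the commutator of nontrivial elements of $U_{10}$ and $U_{02}$ is a nontrivial element of $U_{12}$. The same holds with $1$ and $2$ exchanged. Now (L5) contradicts Lemma~\ref{lem:nounipotent}.
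\end{proof}

\section{The Closing Lemma}\label{sec:closing}

In this section we show that unstable leaves which lie in one block force an approximate algebraic structure.

\begin{defn}\label{defn:T}
For $H\ge2$ and $M\ge1$, let $\cT(H,M)$ be the set of $x\in X$ for which there is a semisimple $\Q$-algebra $\cC\subset\End_\Q(x)$, containing the identity, such that:
\begin{enumerate}
\item $\cC$ is spanned by elements $Z\in\End(x)$ with $\|Z\|<H$ and $\|Z_{0E}\|<H^{-M}$;
\item every nonzero real matrix $T$ that commutes with $\cC$ satisfies $\|T_{20}\|<H^{-M}\|T\|$.
\end{enumerate}
\end{defn}

The set $\cT(H,M)$ is open, because $\End(fx)=f\End(x)f^{-1}$ for $f\in\SL_d(\R)$. In Example~\ref{exm:rankone} one can take $\cC=\Q(\sqrt2)$.

\begin{prop}\label{prop:closing}
Let $\mu$ be an $A$-invariant probability measure supported in $K$. Suppose that $\mu_x^E$ is nontrivial and supported in $E_1$ for almost every $x$. Then for every $M$ there are arbitrarily large $H$ with $\mu(\cT(H,M))\ge1/2$.
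\end{prop}

We keep these hypotheses throughout the section. Let $V(x)\subset E_1$ be the linear span of $\supp\mu_x^E$. It is an $A$-invariant function of $x$. Put $U=V(x)\oplus\R e$, let $\pi$ be the orthogonal projection onto $U^\perp$, and define
\[
\Delta(T)=\|\pi T|_U\|.
\]
Thus $\Delta(T)$ measures how far $T$ is from preserving $U$. We have
\begin{equation}\label{eq:Delta}
\begin{gathered}
\|T_{20}\|\le\Delta(T),\qquad \Delta(g_\tau Tg_{-\tau})\le2^{|\tau|}\Delta(T),\\
\Delta(TT')\le\Delta(T)\|T'\|+\|T\|\Delta(T').
\end{gathered}
\end{equation}

\begin{lem}\label{lem:returns}
Fix a positive integer $M$. As the integer $t$ tends to infinity, the measure of the set of $x$ for which some $T\in\End(x)$ satisfies
\[
\|T\|\le2^{2t},\qquad\Delta(T)\le2^{-Mt},\qquad\|T_{E0}\|\ge2^{-2t}
\]
tends to one.
\end{lem}

\begin{proof}
By (L2) and dominated convergence, it is enough to prove this for almost every $g$-ergodic component, which we again call $\mu$. Its entropy $h$ is positive by (L3). We are free to increase $M$ depending on this component. Put $N=3Mt$.

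\medskip\noindent\emph{Step 1: a digit process.}
Let $x_0$ have law $\mu$. Independently, let the $\omega_j$ be independent and uniform in $\Omega$. Put $x_j=g^jx_0$ and $y_j=u(-\xi_j)x_j$. This is a digit process for $g$. It is ergodic, being the product of an ergodic system and a Bernoulli shift.

The measure $\sigma_0$ is the normalised restriction to $[0,1]^m$ of the translate of $\mu^E_{x_0}$ by $\xi_0$. To see this, let $E$ act diagonally on $X\times(E/\Z^m)$. Since Lebesgue measure is translation invariant, the leafwise measures of $\mu\times\mathrm{Leb}$ are those of $\mu$. The level sets of $y_0$ are plaques of this action, and the past digits are independent of $(x_0,\xi_0)$.

In the same way, $\sigma_{-j}$ describes $\mu^E_{x_0}$ on a cube of side $2^j$, and these cubes almost surely exhaust $E$. So the subspace $V$ of Lemma~\ref{lem:V} is $V(x_0)$.

\medskip\noindent\emph{Step 2: orbits merge.}
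Choose $0<\varrho<1/4$ such that $f\mapsto fx$ is injective on $\{\|f-1\|\le2\varrho\}$ for every $x\in K$. Take a finite partition of $K$ such that any two points $x,x'$ of one atom satisfy $x'=fx$ with $\|f-1\|\le\varrho$. The \emph{itinerary} of $x$ is the list of atoms containing $x,gx,\dots,g^Nx$. If $x$ and $x'=fx$ have the same itinerary, then by injectivity the displacement at time $j$ is $g^jfg^{-j}$. Hence
\begin{equation}\label{eq:bowen}
\|f_{E0}\|\le2^{-N}.
\end{equation}

Condition on $\cF_0$. Say that $\xi'\in\supp\sigma_0$ is a \emph{partner} of $\xi\in\supp\sigma_0$ if $|\xi-\xi'|\ge\varrho2^{-t}$ and the points $g^tu(\xi)y_0$ and $g^tu(\xi')y_0$ have the same itinerary. We claim that $\xi_0$ has a partner with probability tending to one.

Put $\kappa=h/(10M)$. By the Shannon--McMillan theorem and (L3), the following two statements hold with probability tending to one. The itinerary of $x_t$ belongs to a fixed set of at most $2^{(h+\kappa)N}$ itineraries. The ball of radius $2^{-t-N}$ about $\xi_0$ has $\sigma_0$-measure at most $2^{-(h-\kappa)(t+N)}$.

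Two partnerless points $\xi,\xi'$ with the same itinerary satisfy $|\xi-\xi'|<\varrho2^{-t}$. Their displacement at time $t$ is then $u(2^t(\xi'-\xi))$, so $|\xi-\xi'|\le2^{-t-N}$ by \eqref{eq:bowen}. The partnerless points that satisfy the two statements therefore have $\sigma_0$-measure at most
\[
2^{(h+\kappa)N-(h-\kappa)(t+N)}\le2^{-3ht/10}.
\]
This proves the claim.

\medskip\noindent\emph{Step 3: the return matrix.}
Write $\xi=\xi_0$, let $\xi'$ be a partner, and let $f$ be the small element with $g^tu(\xi')y_0=fx_t$. Then
\[
T=u(\xi-\xi')\,g^{-t}fg^t
\]
belongs to $\End(x_0)$, and $\|T\|\ll2^t$. By \eqref{eq:bowen},
\[
Te=f_{00}\,(e+\xi-\xi')+O(2^{-t-N}).
\]
Here $f_{00}\ge3/4$ and $\xi-\xi'\in V$. So $\|T_{E0}\|\gg2^{-t}$ and $|\pi Te|\ll2^{-N}$.

It remains to bound $\pi T$ on $V$. Put $S=u(-\xi)Tu(\xi)\in\End(y_0)$. As $\|S\|\ll2^t$, there are $O(2^{d^2t})$ possibilities for $S$, and their list is $\cF_0$-measurable. The subspace $u(-\xi)U=V\oplus\R(e-\xi)$ is also $\cF_0$-measurable, because $\xi$ is known modulo $V$. Let $\pi_0$ be the orthogonal projection onto its orthogonal complement. We have shown that
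\[
|\pi_0S(e-\xi_0)|\ll2^{-N}.
\]
For each $S$ in the list with $\|\pi_0S|_V\|\ge2^{-N/2}$, apply Lemma~\ref{lem:nonconc} to the map $\xi\mapsto2^{N/2}\pi_0S(e-\xi)$, with $N/3$ in place of $N$. The probability that $\cR(0,N/3)$ holds and one of these $S$ satisfies the last display is $O(2^{d^2t-\gamma Mt})$. This tends to zero if $M>d^2/\gamma$, and $\Prob(\cR(0,N/3))\to1$ by the ergodic theorem.

So with probability tending to one, $\|\pi_0S|_V\|<2^{-N/2}$. Since $Tv=u(\xi)Sv$ for $v\in V$, this gives $\Delta(T)\ll2^{-N/2}$. The three required bounds follow for large $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
Let $M'$ be a large integer, to be fixed in terms of $M$ and $d$, and put $J=12d^2$. For a large integer $t$ and $0\le i\le J$, put
\[
p_i=2t(2M')^i,\qquad q_i=3p_J-p_i .
\]
Let $\cA_i(x)$ be the rational span of the $T\in\End(x)$ with $\|T\|\le2^{p_i}$ and $\Delta(T)\le2^{-q_i}$. These spaces increase with $i$ and have dimension at most $d^2$. So for some $i<J$,
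\[
\int\bigl(\dim\cA_{i+1}-\dim\cA_i\bigr)\,d\mu\le\frac1{12}.
\]
Put $H_0=2^{p_i}$ and $\tau=M'p_i$. By \eqref{eq:Delta}, each of the three spaces
\[
\cA_i(x),\qquad g^{-\tau}\cA_i(g^\tau x)g^\tau,\qquad g^\tau\cA_i(g^{-\tau}x)g^{-\tau}
\]
is contained in $\cA_{i+1}(x)$. They have the same mean dimension, since $\mu$ is invariant. Hence all three equal $\cA_{i+1}(x)$ on a set of measure at least $3/4$. By Lemma~\ref{lem:returns}, if $t$ is large, then on a set of measure at least $3/4$ there is
\begin{equation}\label{eq:Tminus}
T^-\in\cA_i(g^{-\tau}x)\quad\text{with}\quad\|T^-\|\le H_0,\quad\|T^-_{E0}\|\ge H_0^{-1}.
\end{equation}
Fix $x\in\supp\mu$ in both sets, and write $\cA=\cA_i(x)$. Below, the exponent $C$ depends only on $d$.

\medskip\noindent\emph{The space $\cA$ is a semisimple algebra.}
It contains the identity. By \eqref{eq:Delta}, a product of two of its generators lies in $\cA_{i+1}(x)=\cA$, so it is an algebra. Its radical $\mathcal J$ is the kernel of the trace form $(T,T')\mapsto\operatorname{tr}(TT')$ on $\cA$. Put $W=\mathcal J\R^d$. This subspace is rational for $x$, and it is not $\R^d$ because $\mathcal J$ is nilpotent.

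Each of the algebras $g^{\pm\tau}\cA g^{\mp\tau}$ is spanned by elements of $\End(g^{\pm\tau}x)$ of norm at most $H_0$. By Cramer's rule its radical is spanned by such elements of norm at most $H_0^C$. So both lattices $g^{\pm\tau}(x\cap W)$ have covolume at most $H_0^C$. Since $2^{\tau/d}=H_0^{M'/d}$, Lemma~\ref{lem:liouville}(3) gives $W=0$ when $M'$ is large. Thus $\mathcal J=0$.

\medskip\noindent\emph{The commutant.}
Let $\cC$ be the commutant of $\cA$ in $\End_\Q(x)$. It is semisimple, and by the double commutant theorem its real commutant is the real span of $\cA$. By Cramer's rule, $\cC$ is spanned by elements $Z\in\End(x)$ of norm at most $H_0^C$. Each such $Z$ commutes with $T=g^\tau T^-g^{-\tau}\in\cA$. Comparing the $EE$ blocks of $TZ$ and $ZT$ gives
\[
T_{E0}Z_{0E}=Z_{EE}T_{EE}+Z_{E0}T_{0E}-T_{EE}Z_{EE}.
\]
The left side has norm $\|T_{E0}\|\,\|Z_{0E}\|$. By \eqref{eq:Tminus}, we have $\|T_{E0}\|\ge2^\tau H_0^{-1}$ and $\|T_{EE}\|,\|T_{0E}\|\le H_0$. Hence $\|Z_{0E}\|\le H_0^{C-M'}$.

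Finally, let $T$ be a real matrix commuting with $\cC$. Write it in a basis of $\cA$ chosen from the generators. The coefficients are at most $H_0^C\|T\|$, and each generator has $\Delta\le2^{-q_i}\le H_0^{-M'}$. By \eqref{eq:Delta}, $\|T_{20}\|\le H_0^{C-M'}\|T\|$.

So $x\in\cT(H,M)$ with $H=H_0^{C+1}$, provided that $M'\ge(M+1)(C+1)$. Such $x$ fill a set of measure at least $1/2$, and $H\to\infty$ as $t\to\infty$.
\end{proof}

\section{The Boundary Process}\label{sec:boundary}

We now turn positive box dimension into a digit process on a boundary ray of $A^+$.

\begin{prop}\label{prop:boundary}
Suppose that $\cB_K$ has positive upper box dimension. Then, possibly after exchanging $E_1$ and $E_2$, there is a digit process for $b$ such that:
\begin{enumerate}
\item[(B1)] almost surely, $w_rb_tx_0\in K$ for all $r\ge0$ and $t\in\R$;
\item[(B2)] almost surely, $x_0$ contains the standard lattice $\Z^{m_2}\subset E_2$;
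\item[(B3)] its entropy $h$ is positive.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N(\ell)$ be the number of dyadic cubes of side $2^{-\ell}$ that meet $\cB_K$, and put $\ell'=\ell+\lceil\ell/d\rceil$. For $i=1,2$, let $N_i(\ell)$ be the maximum, over dyadic cubes $Q$ of side $2^{-\ell}$, of the number of dyadic cubes of side $2^{-\ell'}$ in $E_i$ that meet the projection of $\cB_K\cap Q$. Then
\[
N(\ell')\le N(\ell)N_1(\ell)N_2(\ell).
\]
If $\log N_1(\ell)$ and $\log N_2(\ell)$ were both $o(\ell)$, iteration would give $\log N(\ell)=o(\ell)$. So we may assume that $N_1(\ell)\ge2^{c\ell}$ for infinitely many $\ell$, with $c>0$ fixed.

For each such $\ell$, choose a set $\Theta_\ell$ of at least $2^{c\ell}$ points $\theta=(\alpha,\beta)\in\cB_K$. We require them to lie in one cube of side $2^{-\ell}$, with the $\alpha$ in distinct dyadic cubes of side $2^{-\ell'}$. Let $\beta_\ell$ be the second component of one of them. For $\theta\in\Theta_\ell$, write $\alpha=\sum_{i\ge1}2^{-i}\omega_i$ in binary, put $\omega_i=0$ for $i\le0$, and define
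\[
y_j=b^ju\Bigl(\sum_{i=1}^j2^{-i}\omega_i+\beta_\ell\Bigr)\Z^d\qquad(j\ge0).
\]
Then $y_{j+1}=u(\omega_{j+1})by_j$, and
\begin{equation}\label{eq:close}
u(\xi_j)y_j=u\bigl(2^{jm_1/(m_1+1)}(\beta_\ell-\beta)\bigr)\,b^j\Lambda_\theta .
\end{equation}
We have $m_1/(m_1+1)\le1-1/d$. So for $j\le\ell'$, the argument of $u$ on the right is $O(2^{-\ell/d^2})$.

Choose $\theta\in\Theta_\ell$ and $j\in[\ell,\ell')$ uniformly, and let $\Prob_\ell$ be the law of $(y_j,(\omega_{j+i})_{i\in\Z})$ on $X\times\Omega^\Z$. By \eqref{eq:close}, these laws are tight. Let $\Prob$ be a limit along a subsequence. It is invariant under the homeomorphism $(y,\omega)\mapsto(u(\omega_1)by,\text{shift of }\omega)$, so it defines a stationary sequence with the required recursion.

For fixed $r\ge0$ and $t$, the element $w_rb_tb^j$ lies in $A^+$ once $j$ is large. So \eqref{eq:close} gives (B1). Property (B2) holds for each $\Prob_\ell$ and is a closed condition.

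For (B3), take a finite partition of $X$ whose boundary is null for the law of $y_0$. Consider the conditional entropy of $\omega_1$ given the atom of $y_0$ and finitely many of the $\omega_i$ with $i\le0$. Under $\Prob_\ell$, these data are functions of $j$ and the first $j$ digits of $\alpha$. By the chain rule, this conditional entropy is at least $\log|\Theta_\ell|/(\ell'-\ell)\ge c$. The bound passes to $\Prob$. By martingale convergence, the conditional entropy of $\omega_1$ given $\cF_0$ is at least $c$.

The $\sigma$-algebras $\cF_j$ increase to the full $\sigma$-algebra, so invariant sets are $\cF_0$-measurable modulo null sets. The conditional entropy is therefore the average of its values on the ergodic components. Choose a component on which it is positive and on which (B1) and (B2) hold.
\end{proof}

\section{Isolation}\label{sec:isolation}

Fix a digit process for $b$ satisfying (B1)--(B3), and let $V\subset E_1$ and $\gamma$ be given by Lemmas~\ref{lem:V} and~\ref{lem:nonconc}. The main result of this section is that its translates avoid the sets of Definition~\ref{defn:T}.

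\begin{prop}\label{prop:isolation}
There is $M$ such that
\[
\lim_{H\to\infty}\ \sup_{r\ge0,\ 0\le t\le1}\Prob\bigl(b_tw_rx_0\in\cT(H,M)\bigr)=0 .
\]
\end{prop}

We first estimate the probability that a long visit begins. For $\delta>0$, $D\in\N$ and $r\ge0$, let $\cG(D,r)$ be the event that some $T\in\End(w_rx_{-D})$ satisfies
\begin{equation}\label{eq:entry}
\|T\|\le2^{\delta D},\qquad\|T_{0E}\|\ge2^{-\delta D},\qquad\|T_{E0}\|\le2^{-D/2}.
\end{equation}

\begin{lem}\label{lem:entry}
If $\delta$ is small enough, then $\Prob\bigl(\bigcup_{D\ge D_0}\cG(D,r_D)\bigr)\to0$ as $D_0\to\infty$, uniformly over all sequences $r_D\ge0$.
\end{lem}

\begin{proof}
Fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
2m\kappa<\frac1{16d},\qquad2d^2\kappa<\frac{\gamma}{20d}.
\end{equation}
We will choose $\delta<\kappa/2$ at the end. Throughout the proof $D$ is large, and the constant $C$ in exponents depends only on $d$. Put
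\[
L=\lceil\kappa D\rceil,\qquad j=-D-L,\qquad N=\lfloor D/10d\rfloor .
\]
Let $\cH_D$ be the event that $\cR(j,N)$ holds and that the observed word $\omega_{j+1}\cdots\omega_{j+L}$ has conditional probability at most $2^{-hL/2}$ given $\cF_j$. Both conditions concern windows whose length is proportional to their distance from $0$. So by the ergodic theorem, almost surely $\cH_D$ holds for all large $D$. These events do not involve $r$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\Prob\bigl(\cG(D,r)\cap\cH_D\bigr)\ll2^{-cD}
\end{equation}
for some $c>0$, uniformly in $r\ge0$.

\medskip\noindent\emph{Step 1: an approximate eigenvalue.}
Let $T$ satisfy \eqref{eq:entry}. The last column of $T-T_{00}$ has norm at most $2^{-D/2}$. So $|\det(T-T_{00})|\le2^{-D/3}$ if $\delta$ is small, and some eigenvalue of $T$ is within $2^{-D/3d}$ of $T_{00}$. Its real part $\lambda$ satisfies
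\[
|(T-\lambda)e|\le2\cdot2^{-D/3d}.
\]
The characteristic polynomial of $T$ has integer coefficients of size $O(2^{d\delta D})$. Hence $\lambda$ belongs to a fixed set $\Sigma$ with $|\Sigma|\le2^{C\delta D}$.

Condition on $\cF_j$, and put $y=w_ry_j$. This lattice lies in a fixed compact set. We have $w_rx_{-D}=b^Lu(\xi_j)y$. For $S\in\End(y)$ and $\xi\in\supp\sigma_j$, write
\[
T_S(\xi)=b^Lu(\xi)Su(-\xi)b^{-L}.
\]
Say that $\xi$ \emph{realises} $(S,\lambda)\in\End(y)\times\Sigma$ if $T_S(\xi)$ satisfies \eqref{eq:entry} and
\begin{equation}\label{eq:eigen}
|(S-\lambda)(e-\xi)|\le2^{-D/4d}.
\end{equation}
The vector $e$ spans the eigenspace of $b$ with the smallest eigenvalue, so $|b^{-L}Yb^Le|\le|Ye|$ for every matrix $Y$. It follows that on $\cG(D,r)$, the point $\xi_j$ realises some pair.

A realised pair has $\|S\|\le2^{2L}$, so there are $O(2^{2d^2L+C\delta D})$ of them. Call a realised pair \emph{flat} if $\|(S-\lambda)|_V\|\le2^{-D/8d}$.

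\medskip\noindent\emph{Step 2: pairs that are not flat.}
For such a pair, apply Lemma~\ref{lem:nonconc} to $\xi\mapsto2^{D/8d}(S-\lambda)(e-\xi)$. The conditional probability that $\cH_D$ holds and $\xi_j$ satisfies \eqref{eq:eigen} is $O(2^{-\gamma N})$. Altogether these pairs contribute
\begin{equation}\label{eq:nonflat}
O\bigl(2^{2d^2L+C\delta D-\gamma N}\bigr).
\end{equation}

\medskip\noindent\emph{Step 3: there are few flat pairs.}
Let $(S,\lambda)$ and $(S',\lambda)$ be flat, and let them be realised by $\xi$ and $\xi'$. Since $\xi-\xi'\in V$, flatness and \eqref{eq:eigen} give $|(S-S')(e-\xi)|\ll2^{-D/8d}$. So the matrix
\[
Y=u(\xi)(S-S')u(-\xi)\in\End(u(\xi)y)
\]
satisfies $\|Y\|\ll2^{2L}$ and $|Ye|\ll2^{-D/8d}$. By (B1) and the closedness of $K$, almost surely $g_tu(\xi)y\in K$ for all $t\ge0$ and all $\xi\in\supp\sigma_j$. Lemma~\ref{lem:liouville}(1) and \eqref{eq:kappa} now force $Y=0$. Hence there is at most one flat pair for each $\lambda\in\Sigma$.

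\medskip\noindent\emph{Step 4: each pair prescribes the digits.}
Suppose that $\xi$ and $\xi'$ realise the same pair. Put $T=T_S(\xi)$ and $s=2^L(\xi'-\xi)$. Then $T_S(\xi')=u(s)Tu(-s)$, and the $EE$ block of this matrix is $T_{EE}+s\,T_{0E}$. Both $T$ and $T_S(\xi')$ satisfy \eqref{eq:entry}, so $|s|\le2\cdot2^{2\delta D}$. Therefore the points that realise a given pair are compatible with at most $2^{C\delta D}$ words $\omega_{j+1}\cdots\omega_{j+L}$. On $\cH_D$, the observed word has conditional probability at most $2^{-hL/2}$. By Step 3, the flat pairs contribute at most
\begin{equation}\label{eq:flat}
2^{C\delta D-hL/2}.
\end{equation}

By \eqref{eq:kappa}, both \eqref{eq:nonflat} and \eqref{eq:flat} decay exponentially in $D$ once $\delta$ is small enough. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolation}]
For $0\le t\le1$, $M\ge4$ and large $H$, we have $b_{-t}\cT(H,M)\subset\cT(H^2,M/4)$. So it is enough to treat $t=0$. Fix $\delta<1/2$ as in Lemma~\ref{lem:entry}. Let $M$ be large in terms of $d$ and $\delta$, and let $H$ be large.

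Suppose that $w_rx_0\in\cT(H,M)$. Let $\cC$ be the algebra, choose a basis among the elements in Definition~\ref{defn:T}(1), and let $\zeta<H^{-M}$ be the maximum of $\|Z_{0E}\|$ over this basis. We follow the orbit of $g_{-t}$ from $w_rx_0$. At time $t=r$ it reaches the lattice
\[
z=g_{-r}w_rx_0=b_{-r}x_0 .
\]

\medskip\noindent\emph{Claim: $2^r\zeta>H^{-d}$.}
Suppose not. For each basis element $Z$, the matrix $Z'=g_{-r}Zg_r\in\End(z)$ then satisfies $\|Z'\|\le3H$ and $\|Z'_{0E}\|\le H^{-d}$. By (B1) and (B2), Lemma~\ref{lem:liouville}(2) applies to $z$. Let $v$ be a standard basis vector of $E_2$. The vector $Z'v\in z$ has $E_1$-component at most $3H$ and $e$-component at most $H^{-d}$. Since $m_1<d$ and $H$ is large, it must lie in $E_2$.

Thus the semisimple algebra $\cC'=g_{-r}\cC g_r$ preserves $E_2$, which is rational for $z$. So there is a rational projection onto $E_2$ that commutes with $\cC'$. In a bounded basis of $z$, the conditions that $T$ commutes with $\cC'$ and has image in $E_2$ are linear equations with integer coefficients of size $O(H)$. They have a nonzero solution. Hence they have a nonzero solution $T\in\End(z)$ with $\|T\|\le H^C$, where $C$ depends only on $d$.

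The matrix $g_rTg_{-r}$ commutes with $\cC$. By Definition~\ref{defn:T}(2),
\[
|Te|=\|T_{20}\|=2^{-r}\|(g_rTg_{-r})_{20}\|\le2^{-r}H^{-M}\|g_rTg_{-r}\|\le H^{C-M}.
\]
By (B1), $g_tz\in K$ for all $t\ge0$. So Lemma~\ref{lem:liouville}(1) gives $|Te|\gg H^{-Cm}$. This is a contradiction when $M>Cd+1$, and the claim follows.

\medskip
In particular $\zeta>0$. Let $D$ be the largest integer with $2^D\zeta\le H^{-d}$. Then $2^D>H^{M-d}/2$, and the claim gives $D<r$. Take a basis element $Z$ with $\|Z_{0E}\|=\zeta$. The matrix $T=g_{-D}Zg_D$ belongs to $\End(w_{r-D}x_{-D})$, and
\[
\|T\|\le3H,\qquad\|T_{0E}\|>H^{-d}/2,\qquad\|T_{E0}\|\le H2^{-D}.
\]
If $\delta(M-d)>d+1$, these bounds imply \eqref{eq:entry}. So $\cG(D,r-D)$ holds for some $D$ with $(M-d)\log H-1<D<r$. Lemma~\ref{lem:entry} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:dyn}}\label{sec:proof}

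\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Suppose that $\cB_K$ has positive upper box dimension, and take the process of Proposition~\ref{prop:boundary}. Let $\mu_R$ be the law of $b_tw_rx_0$, where $t\in[0,1]$ and $r\in[0,R]$ are uniform and independent of each other and of the process. By (B1), $\mu_R$ is supported in $K$. Let $\mu$ be a limit of $\mu_R$ along a sequence $R\to\infty$. Since the law of $x_0$ is $b$-invariant, $\mu$ is $A$-invariant.

Let $X_+$ be the set where $\mu_x^{10}$ is nontrivial. It is $A$-invariant, and we claim that $\mu(X_+)>0$. Let $\xi_0'$ be a copy of $\xi_0$ that is conditionally independent of it given $\cF_0$, and put
\[
x=b_tw_rx_0,\qquad s=2^t(\xi_0'-\xi_0)\in E_1 .
\]
Both $x$ and $u(s)x$ have law $\mu_R$. The law of $s$ does not depend on $R$, and by Lemma~\ref{lem:V} it has no atom at $0$. Passing to a limit, we obtain a random pair $(x,s)$ such that $s\ne0$ almost surely and both $x$ and $u(s)x$ have law $\mu$. If $\mu_x^{10}$ were trivial almost everywhere, this would contradict (L1). This proves the claim.

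Let $\mu_+$ be the normalised restriction of $\mu$ to $X_+$. By (L2), (L4) and Proposition~\ref{prop:oneblock}, its leafwise measures along $u(E)$ are nontrivial and supported in $E_1$. Take $M$ from Proposition~\ref{prop:isolation}. By Proposition~\ref{prop:closing}, there are arbitrarily large $H$ with
\[
\mu(\cT(H,M))\ge\mu(X_+)/2 .
\]
On the other hand, $\cT(H,M)$ is open, so $\mu(\cT(H,M))\le\sup_R\mu_R(\cT(H,M))$. By Proposition~\ref{prop:isolation}, the right side tends to zero as $H\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to the notation of the introduction. Let $\Lambda_\theta$ be the lattice of vectors $(p+\theta q,q)$. Consider the cone of matrices of determinant one of the form
\[
a=\diag\bigl(2^{t_1}I_{m_1},\dots,2^{t_k}I_{m_k},2^{-s_1}I_{n_1},\dots,2^{-s_r}I_{n_r}\bigr),\qquad t_i,s_j\ge0 .
\]
Suppose that $a\Lambda_\theta$ has a primitive vector of supremum norm at most $\delta<1$. The corresponding $(p,q)$ has $q\ne0$, and it satisfies
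\[
\|\rho_i(p+\theta q)\|_\infty\le\delta2^{-t_i},\qquad\max\{1,\|\rho_j'(q)\|_\infty\}\le2^{s_j}.
\]
Hence $\Pi(\theta,p,q)\le\delta^m$. By Mahler's criterion, if $\theta\in\cE$, then the orbit of $\Lambda_\theta$ under the cone is bounded.

Let $n=1$, so that $k\ge2$. The subcone $t_2=\dots=t_k$ is the cone $A^+$ for the block sizes $m_1$ and $m-m_1$. So $\cE$ is covered by the integer translates of the sets $\cB_K$, as $K$ runs through a countable exhaustion of $X$. Theorem~\ref{thm:dyn} applies to each of them.

Let $m=1$, so that $r\ge2$. After a permutation of coordinates, the dual of $a\Lambda_\theta$ is
\[
\diag\bigl(2^{s_1}I_{n_1},\dots,2^{s_r}I_{n_r},2^{-t_1}\bigr)\Lambda_{-\theta^{\mathsf T}} .
\]
Duality preserves bounded sets of lattices, so the previous case applies to $-\theta^{\mathsf T}$.
\end{proof}

\section*{Table of Notations}

\begin{center}
\renewcommand{\arraystretch}{1.25}
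\begin{tabular}{ll}
\hline
$\cE$ & the exceptional set\\
$\cB_K$ & the $\theta\in[0,1)^m$ with $A^+\Lambda_\theta\subset K$\\
$E_1,E_2,\R e$ & the three blocks of $\R^d$, with $E=E_1\oplus E_2$\\
$g_t,\ b_t,\ w_t$ & the standard flow, the boundary flow, and $g_tb_{-t}$\\
$\End(x)$ & the matrices that map the lattice $x$ into itself\\
$\mu_x^{ij},\ \mu_x^E$ & leafwise measures along $U_{ij}$ and $u(E)$\\
$y_j,\omega_j,\xi_j,x_j,\sigma_j,V$ & the data of a digit process (Section~\ref{sec:digit})\\
$\cR(j,N)$ & at least half of the times in $[j,j+N)$ are regular\\
$\cT(H,M)$ & lattices with an approximate algebra (Definition~\ref{defn:T})\\
$\cG(D,r)$ & the event defined by \eqref{eq:entry}\\
\hline
\end{tabular}
\end{center}

\end{document}
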